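\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diverge}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title[Partial Regularity for Hessian Equations]{Partial regularity for the complex Monge--Amp\`ere and $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the singular sets of weak solutions to two non-uniformly elliptic equations with smooth positive right-hand side. A Lipschitz solution to the complex Monge--Amp\`ere equation in $\C^n$ is smooth outside a closed set of Hausdorff dimension at most $2n-1$. For a $C^\beta$ solution the bound is $2n-\beta$. Every admissible viscosity solution to the $k$-Hessian equation in $\R^n$, convex or not, is smooth outside a closed set of $\mathcal H^{n-1}$-measure zero. The numbers $2n-1$ and $n-1$ are optimal when $n\geq3$ and $k\geq3$, respectively.
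\end{abstract}

\maketitle

\section{Introduction}

For a symmetric or Hermitian $n\times n$ matrix $M$, let $\sigma_k(M)$ be the $k$-th elementary symmetric function of its eigenvalues. Given a smooth function $f>0$, the \emph{$k$-Hessian equation} is
\begin{equation}\label{real}
 \sigma_k(D^2u)=f \quad\text{in }\Omega\subset\R^n,\qquad 2\leq k\leq n,
\end{equation}
and the \emph{complex Monge--Amp\`ere equation} is
\begin{equation}\label{complex}
 \det(u_{a\bar b})=f \quad\text{in }\Omega\subset\C^n,\qquad n\geq2.
\end{equation}
The first is elliptic when $\sigma_1(D^2u),\ldots,\sigma_k(D^2u)$ are positive, and the second when $u$ is strictly plurisubharmonic. In both cases the ellipticity degenerates as the Hessian becomes large.

Equation \eqref{real} interpolates between the Poisson and Monge--Amp\`ere equations, while \eqref{complex} prescribes the volume form of a K\"ahler metric. Their weak solutions are well understood from the point of view of potential theory \cite{BT1,TW}, but they need not be smooth, even when $f=1$. It is therefore natural to ask how large the singular set $\Sigma$ can be.

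We give sharp answers to this question. We first show that a $C^\beta$ solution of \eqref{complex}, $0<\beta<2$, is smooth away from a closed set of Hausdorff dimension at most $2n-\beta$. The same proof gives $n-\beta$ for \eqref{real} (Theorem \ref{main1}). In particular, Lipschitz solutions of \eqref{complex} satisfy $\dim\Sigma\leq2n-1$, which is optimal for $n\geq3$. An example shows that merely bounded solutions can be nowhere smooth. We then prove that every continuous solution of \eqref{real} satisfies $\mathcal H^{n-1}(\Sigma)=0$ (Theorem \ref{main2}), which is optimal for $3\leq k\leq n$. As consequences, we obtain $W^{2,1}$ regularity and unique continuation for \eqref{real}.

Our starting point is the argument used by Dimler \cite[Section 4]{Di} for viscosity solutions of the minimal surface system, following Armstrong, Silvestre, and Smart \cite{ASS}. A flatness theorem of Savin shows that a singular point is non-flat at every scale, and an integral estimate limits the number of non-flat balls. In those works the integral estimate is the $W^{2,\epsilon}$ estimate, which requires uniform ellipticity. We replace it by an estimate for the mollification $u_\ell$ of $u$ at scale $\ell$. By concavity, $u_\ell$ is essentially a subsolution, and the amount by which it fails to be a solution controls the relative oscillation of the Hessian of $u$. By the divergence structure, the integral of this defect is controlled by $\|u_\ell-u\|_{L^\infty}$. Neither step involves ellipticity constants. For the endpoint result, we instead count the points at which $u$ touches a comparison function.

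Singular solutions of \eqref{real} for $k\geq3$ are due to Pogorelov and Urbas \cite{U1}, and singular solutions of \eqref{complex} to B\l ocki \cite{Bl} and He \cite{He}. Solutions are smooth if they are assumed to lie in $C^{1,\alpha}$ or $W^{2,p}$ with large enough exponents; see \cite{U2} for \eqref{real} and \cite{BD} for \eqref{complex}. The work closest to ours is that of Mooney \cite{M1} on the real Monge--Amp\`ere equation, $k=n$. He proved that $\mathcal H^{n-1}(\Sigma)=0$ and constructed examples with $\dim\Sigma$ arbitrarily close to $n-1$. His proof relies on supporting planes and sections of convex functions, which are not available for general solutions of \eqref{real} or \eqref{complex}.

For $k<n$, the singular set is known to have Lebesgue measure zero. This follows from \cite{CT} and \cite{Sa} when $k>n/2$; see Shankar and Yuan \cite{SY} for $k=2$ and Fan \cite{Fa} for general $k$. The case $k=2$ is exceptional, since full regularity is known there for convex solutions \cite{M2} and at least in dimensions $n\leq4$ \cite{WY,SY} when $f=1$. We claim no novelty for $\mathcal H^{n-1}(\Sigma)=0$ when $k=2$ or when $u$ is convex. To our knowledge, no bound for $\dim\Sigma$ below the ambient dimension was known for general solutions of \eqref{real} with $3\leq k<n$, or for Lipschitz solutions of \eqref{complex}.

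\section{Preliminaries}

We treat the two equations together by writing them as
\begin{equation}\label{eq}
 P(Hu)=f\quad\text{in }\Omega\subset\R^d,\qquad P:=\sigma_k .
\end{equation}
In the \emph{real case}, $d=n$ and $Hu=D^2u$. In the \emph{complex case}, $d=2n$, $k=n$, and $Hu=(u_{a\bar b})$. Throughout, $f\in C^\infty(\Omega)$ is positive, $\mathcal H^s$ is the $s$-dimensional Hausdorff measure, and $\dim$ is the Hausdorff dimension.

\subsection{The Admissible Cone}
Let $\Gamma:=\{M:\sigma_1(M),\ldots,\sigma_k(M)>0\}$. A smooth function $w$ is \emph{admissible} if $Hw\in\Gamma$. We use the following standard facts \cite{Ga,CNS,TW}.
\begin{enumerate}
\item[(P1)] $\Gamma$ is an open convex cone, stable under adding non-negative matrices. The function $P^{1/k}$ is concave on $\Gamma$, and $P=0$ on $\partial\Gamma$.
\item[(P2)] If $A\in\Gamma$, then $P(M+tA)=P(A)\prod_{i=1}^k(t+\mu_i)$ with real numbers $\mu_i=\mu_i(M)$. We have $M-sA\in\overline\Gamma$ for $s\leq\min\mu_i$ and $sA-M\in\overline\Gamma$ for $s\geq\max\mu_i$. If $M\in\Gamma$, then all $\mu_i$ are positive.
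\item[(P3)] Write the derivative of $\sigma_j$ at $M$ as $N\mapsto\tr(S_j(M)N)$. For $M\in\Gamma$ and $1\leq j\leq k$, the matrix $S_j(M)$ is positive definite with trace $(n-j+1)\sigma_{j-1}(M)$. For smooth $w$, the matrix $S_j(Hw)$ is divergence free. Hence, for smooth $\psi$ and $\varphi\in C_0^\infty$,
\[
 \int\varphi\,\tr\big(S_j(Hw)H\psi\big)=\int\psi\,\tr\big(S_j(Hw)H\varphi\big).
\]
\item[(P4)] $|M|\leq\tr M$ on $\overline\Gamma$, because $|M|^2=\sigma_1^2-2\sigma_2$.
\end{enumerate}

The next lemma is the Chern--Levine--Nirenberg inequality; see \cite{BT1,TW}.

\begin{lem}\label{CLN}
If $w$ is smooth and admissible in a ball $B$ and $K\subset B$ is compact, then
\[
 \int_K\sigma_j(Hw)\leq C(K,B)\|w\|_{L^\infty(B)}^j\qquad\text{for }0\leq j\leq k.
\]
\end{lem}
\begin{proof}
Let $\varphi\geq0$ be a cut-off function. Since $j\sigma_j(M)=\tr(S_j(M)M)$, (P3) gives
\[
 j\int\varphi\,\sigma_j(Hw)=\int w\,\tr\big(S_j(Hw)H\varphi\big)\leq C\|w\|_{L^\infty}\int_{\operatorname{supp}\varphi}\sigma_{j-1}(Hw).
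\]
The claim follows by induction on $j$.
\end{proof}

\subsection{Notions of Solution}
Set $F:=P^{1/k}$ on $\Gamma$ and $F:=0$ elsewhere. This function is continuous and degenerate elliptic.

\begin{defn}[Solution]
A solution of \eqref{eq} is a continuous viscosity solution of $F(Hu)=f^{1/k}$. A point is regular if $u$ is $C^\infty$ in a neighborhood of it. The singular set $\Sigma$ consists of the remaining points of $\Omega$, and is relatively closed.
\end{defn}

In the real case these are the usual admissible viscosity solutions. In the complex case they are the continuous plurisubharmonic solutions in the sense of Bedford and Taylor \cite{EGZ}. For $0<\beta<2$, we write $u\in C^\beta$ if $u$ is locally $\beta$-H\"older ($\beta<1$), Lipschitz ($\beta=1$), or $C^{1,\beta-1}$ ($\beta>1$).

\subsection{Approximation and A Priori Estimates}
In a ball $B\Subset\Omega$, the Dirichlet problem for \eqref{eq} with smooth boundary data has an admissible solution in $C^\infty(\overline B)$ \cite{CNS,CKNS}.

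\begin{lem}[Approximation]\label{approx}
Let $u$ be a solution and $B\Subset\Omega$ a ball. There are admissible solutions $u^j\in C^\infty(\overline B)$ of \eqref{eq} with $u^j\to u$ uniformly on $\overline B$. Moreover, $Hu$ is a matrix-valued Radon measure.
\end{lem}
\begin{proof}
Solve the Dirichlet problem with smooth data converging uniformly to $u|_{\partial B}$. For small $\epsilon>0$, the functions $(1\pm\epsilon)u^j$ are a strict classical subsolution and supersolution, so they can be compared with $u$. Letting $\epsilon\to0$ gives $\sup_B|u-u^j|\leq\sup_{\partial B}|u-u^j|$. By (P4) and Lemma \ref{CLN}, $Hu^j$ is locally bounded in $L^1$.
\end{proof}

We need three known estimates. The first is \cite[Theorem 1.1]{Sa}.

\begin{thm}[Small Perturbation Theorem]\label{savin}
Let $G(M,x)$ be degenerate elliptic, with $G(0,x)=0$ for $x\in B_1$. Suppose that on $\{|M|\leq\delta\}\times B_1$ it is uniformly elliptic and of class $C^2$. There is $\epsilon_0>0$, depending only on $d$, $\delta$, the ellipticity constants, and the $C^2$ norm, such that any viscosity solution of $G(D^2w,x)=0$ with $\|w\|_{L^\infty(B_1)}\leq\epsilon_0$ satisfies $\|w\|_{C^{2,\alpha}(B_{1/2})}\leq\delta$ for some $\alpha>0$.
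\end{thm}

The other two hold in the real case. The gradient estimate is due to Trudinger \cite{Tr} and to Chou and Wang \cite{CW}. We state it in the form obtained by scaling.

\begin{thm}[Gradient Estimate]\label{grad}
If $u$ is a smooth admissible solution of \eqref{real} in $B_r(x)$ and $r\leq1$, then
\[
 |Du(x)|\leq C(n,k)\big(r^{-1}\|u\|_{L^\infty(B_r(x))}+\|f^{1/k}\|_{C^{0,1}(B_r(x))}\big).
\]
\end{thm}

By Lemma \ref{approx}, all solutions of \eqref{real} are locally Lipschitz and obey the same bound almost everywhere.

\begin{thm}[Pogorelov Estimate, \cite{CW}]\label{pog}
Let $D\Subset\Omega$ be open. Let $u$ and $g$ be smooth and admissible near $\overline D$, and suppose $u$ solves \eqref{real}. If $g>u$ in $D$ and $g=u$ on $\partial D$, then $(g-u)^4|D^2u|\leq C$ in $D$. Here $C$ depends only on $n$, $k$, and bounds for $1/f$, $\|f\|_{C^{1,1}}$, the diameter of $D$, and the $C^1(\overline D)$ norms of $u$ and $g$.
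\end{thm}

\section{Partial Regularity for H\"older Solutions}

In this section $u\in C^\beta$ is a solution in either the real or the complex case. We fix concentric balls $B'\Subset B\Subset\Omega$. Constants may depend on these balls, on $f$, and on $u$, but not on the scale.

\subsection{The Defect of a Mollification}
Let $\rho\geq0$ be a smooth radial kernel of integral one, supported in $B_1$ and positive on $\overline{B_{1/2}}$. Set $\rho_\ell:=\ell^{-d}\rho(\cdot/\ell)$ and $u_\ell:=u*\rho_\ell$. Since $\rho$ is even, $\|u_\ell-u\|_{L^\infty(B)}\leq C\ell^\beta$.

\begin{prop}[Integral Estimate]\label{defect}
There is a constant $C_0$ such that, for small $\ell$, the function $u_\ell$ is admissible in $B'$ and the defect
\[
 \delta_\ell:=P(Hu_\ell)-f+C_0\ell^2
\]
satisfies $\delta_\ell\geq0$ in $B'$ and $\int_{B'}\delta_\ell\leq C\ell^\beta$.
\end{prop}
\begin{proof}
Fix $\varphi\in C_0^\infty(B)$ with $\varphi\geq0$ and $\varphi=1$ on $B'$. Let $u^j$ be as in Lemma \ref{approx}. By (P1) and Jensen's inequality, near the support of $\varphi$ the function $u^j_\ell$ is admissible and
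\[
 P(Hu^j_\ell)^{1/k}\geq(f^{1/k})_\ell\geq f^{1/k}-C\ell^2 .
\]
For fixed $\ell$ we have $u^j_\ell\to u_\ell$ smoothly there. Hence $u_\ell$ is admissible and $\delta_\ell\geq0$ on $\operatorname{supp}\varphi$ if $C_0$ is large.

The functions $w_t:=(1-t)u^j+tu^j_\ell$ are admissible and uniformly bounded. By (P3) and Lemma \ref{CLN},
\begin{align*}
 \int\varphi\,\big(P(Hu^j_\ell)-f\big)
 &=\int_0^1\!\!\int\varphi\,\tr\big(S_k(Hw_t)H(u^j_\ell-u^j)\big)\,dx\,dt\\
 &=\int_0^1\!\!\int(u^j_\ell-u^j)\tr\big(S_k(Hw_t)H\varphi\big)\,dx\,dt\\
 &\leq C\sup_{\operatorname{supp}\varphi}|u^j_\ell-u^j|.
\end{align*}
Letting $j\to\infty$ gives $\int\varphi\,\delta_\ell\leq C\ell^\beta$.
\end{proof}

We next show that a small defect forces the Hessian to be nearly constant. It is essential that the constant below does not depend on $A$.

\begin{lem}[Quantitative Concavity]\label{concave}
Let $\eta$ be a probability measure with compact support in $\Gamma$ and barycenter $A$. If $0<\delta<1$ and $P(M)\geq(1-\delta)P(A)$ on the support of $\eta$, then
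\[
 \int|M-A|\,d\eta(M)\leq C(k)\sqrt\delta\,\tr A .
\]
\end{lem}
\begin{proof}
Let $\mu_i(M)>0$ be as in (P2). Denote their largest and smallest values by $\mu_\pm$, their arithmetic mean by $a$, and their geometric mean by $g$. Comparing coefficients in (P2), we find
\[
 a=\frac{\tr(S_k(A)M)}{kP(A)},\qquad g=\Big(\frac{P(M)}{P(A)}\Big)^{1/k}\geq1-\delta .
\]
The function $a$ is linear in $M$ and equals $1$ at $A$, so $\int a\,d\eta=1$. Since $g\leq a$, it follows that
\[
 \int(a-g)\,d\eta\leq\delta,\qquad \int|g-1|\,d\eta\leq2\delta .
\]
Replacing both $\mu_+$ and $\mu_-$ by $\sqrt{\mu_+\mu_-}$ preserves $g$ and lowers $a$ by $(\sqrt{\mu_+}-\sqrt{\mu_-})^2/k$. This quantity is therefore at most $a-g$. Using also $\mu_+\leq ka$, we get
\[
 \mu_+-\mu_-\leq2k\sqrt{a(a-g)} .
\]
Set $m:=\max_i|\mu_i-1|\leq\mu_+-\mu_-+|g-1|$. By the Cauchy--Schwarz inequality, $\int m\,d\eta\leq2k\sqrt\delta+2\delta$.

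Finally, $M-(1-m)A$ and $(1+m)A-M$ lie in $\overline\Gamma$. By (P4),
\[
 |M-A|\leq\tr\big(M-(1-m)A\big)+m\tr A\leq3m\tr A .
\]
Integrating completes the proof.
\end{proof}

\begin{coro}\label{osc}
Let $0<\gamma<1$ and let $\ell$ be small. If $x\in B'$ and $\delta_\ell(x)\leq\ell^\gamma$, then $A:=Hu_\ell(x)$ satisfies
\[
 |Hu-A\,dy|\big(B_{\ell/2}(x)\big)\leq C\ell^{d+\gamma/2}\tr A .
\]
\end{coro}
\begin{proof}
Let $\eta$ be the image of $\rho_\ell(x-y)\,dy$ under $y\mapsto Hu^j(y)$. Its barycenter is $A^j:=Hu^j_\ell(x)$, which tends to $A$. For large $j$ we have $P(A^j)\leq f(x)+2\ell^\gamma$, while $P(Hu^j)=f\geq f(x)-C\ell$ in $B_\ell(x)$. Lemma \ref{concave} with $\delta=C\ell^\gamma$ gives
\[
 \int_{B_{\ell/2}(x)}|Hu^j-A^j|\,dy\leq C\ell^{d+\gamma/2}\tr A^j .
\]
Now use the lower semi-continuity of the total variation.
\end{proof}

\subsection{A Criterion for Regularity}
Corollary \ref{osc} gives flatness in an integral sense, while Theorem \ref{savin} needs it in $L^\infty$. The first step is a Poincar\'e inequality.

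\begin{lem}\label{poincare}
There is $R=R(d)\geq4$ with the following property. If $v\in L^1(B_R)$ and $Hv$ is a finite measure, then there is a smooth function $p$ with $Hp=0$ in $B_4$ and
\[
 \|v-p\|_{L^1(B_4)}\leq C|Hv|(B_R).
\]
\end{lem}
\begin{proof}
In the real case, apply the usual Poincar\'e inequality twice.

In the complex case, set $\epsilon:=|Hv|(B_R)$. Write $v=N+g$, where $N$ is the Newtonian potential of the measure $\Delta v$ restricted to $B_R$. Then $\|N\|_{L^1(B_R)}\leq C\epsilon$ and $g$ is harmonic. By the mean value property,
\[
 Hg=(Hv)*\rho-N*H\rho\quad\text{in }B_{R/2},
\]
so $|Hg|\leq C\epsilon$ there.

By the derivative estimates for harmonic functions, there is $c=c(n)\in(0,1)$ such that $g(z)=G(z,\bar z)$ with $G$ holomorphic in $\{|z|,|\zeta|<cR\}$. The same estimates, applied to the entries of $Hg$, give $|G_{z_a\zeta_b}|\leq C\epsilon$ on this set. Take $R=4/c$ and
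\[
 p(z):=G(z,0)+G(0,\bar z)-G(0,0).
\]
Then $p$ is real and pluriharmonic, and in $B_4$
\[
 |g(z)-p(z)|=\Big|\int_0^1\!\!\int_0^1\sum_{a,b}G_{z_a\zeta_b}(sz,t\bar z)\,z_a\bar z_b\,ds\,dt\Big|\leq C\epsilon .\qedhere
\]
\end{proof}

\begin{prop}[$\epsilon$-Regularity]\label{epsreg}
Let $x_0\in\Omega$, $0<\theta\leq1$, and $A\in\Gamma$ with $P(A)=f(x_0)$. If
\[
 |Hu-A\,dy|\big(B_r(x_0)\big)\leq Cr^{d+\theta}\quad\text{for all small }r,
\]
then $x_0$ is a regular point.
\end{prop}
\begin{proof}
Assume $x_0=0$. Let $q$ be the quadratic form with $Hq=A$, taken to be Hermitian in the complex case. Apply Lemma \ref{poincare} to $r^{-2}u(r\,\cdot)-q$ to obtain $p_r$, and set
\[
 U_r:=r^{-2}u(r\,\cdot)-p_r .
\]
Then $U_r$ is a solution of $P(HU_r)=f(r\,\cdot)$ in $B_4$, and
\begin{equation}\label{L1}
 \|U_r-q\|_{L^1(B_4)}\leq Cr^\theta .
\end{equation}
We claim that $U_r\to q$ uniformly in $B_1$ as $r\to0$.

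\smallskip
\emph{The real case.} We use an interpolation argument as in \cite{CT,SY}. Suppose $(3-|x|)^n|U_r(x)|$ attains its maximum $L>0$ over $\overline{B_3}$ at $x_1$, and set $s:=3-|x_1|$. Then $|U_r|\leq2^nLs^{-n}$ in $B_{s/2}(x_1)$. By Theorem \ref{grad},
\[
 |DU_r|\leq C(Ls^{-n-1}+1)\quad\text{in }B_{s/4}(x_1).
\]
For $0<\tau<1/4$, compare $U_r(x_1)$ with its average over $B_{\tau s}(x_1)$. This gives
\[
 L\leq C\tau^{-n}\|U_r\|_{L^1(B_4)}+C\tau L+C .
\]
Choosing $\tau$ small, we see that $L$ is bounded independently of $r$. By Theorem \ref{grad} again, the functions $U_r$ are uniformly Lipschitz in $B_1$. The claim follows from \eqref{L1}.

\smallskip
\emph{The complex case.} No gradient estimate is available here. Instead we use the H\"older bound, which enters only through its logarithm. Let $\alpha:=\min\{\beta,1\}$. The function $p_r$ is harmonic with $\|p_r\|_{L^1(B_4)}\leq Cr^{-2}$, so $[U_r]_{C^\alpha(B_3)}\leq Cr^{-2}$.

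Fix $x\in B_1$ and set
\[
 V(y):=U_r(y)-q(y)+q(y-x),\qquad m(t):=\max_{\overline{B_t}(x)}V .
\]
Since $V-U_r$ is affine, $V$ is plurisubharmonic. Hence $m$ is a non-decreasing convex function of $\log t$.

Take $t:=r^{\theta/(d+2)}$. By \eqref{L1}, $\|V\|_{L^1(B_{4t}(x))}\leq Ct^{d+2}$. The sub-mean value inequality gives $m(2t)\leq Ct^2$. Since a maximum is at least an average, $m(t)\geq-Ct^2$. For $s:=r^{3/\alpha}<t$, convexity yields
\[
 m(s)\geq m(t)-\frac{\log(t/s)}{\log2}\big(m(2t)-m(t)\big)\geq-Ct^2|\log r| .
\]
The H\"older bound gives $V(x)\geq m(s)-Cr^{-2}s^\alpha=m(s)-Cr$. Therefore
\[
 -Ct^2|\log r|-Cr\leq V(x)\leq Ct^2 .
\]
As $V(x)=U_r(x)-q(x)$ and $t$ is a positive power of $r$, the claim follows.

\smallskip
\emph{Conclusion.} The linearization of $P(H\,\cdot)$ at $q$ is an elliptic operator with constant coefficients, and $f(r\,\cdot)\to P(A)$ smoothly. By the implicit function theorem, for small $r$ there are solutions $q_r$ of $P(Hq_r)=f(r\,\cdot)$ in $B_1$ with $q_r\to q$ in $C^{4,1/2}(\overline{B_1})$. The difference $w:=U_r-q_r$ is a viscosity solution of
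\[
 F\big(Hq_r(x)+Hw\big)-f(rx)^{1/k}=0 .
\]
Since $A\in\Gamma$, this equation satisfies the hypotheses of Theorem \ref{savin} with constants independent of $r$. By the claim, $\|w\|_{L^\infty(B_1)}\to0$. Thus $w$ is $C^{2,\alpha'}$ in $B_{1/2}$ for some $\alpha'>0$ once $r$ is small. Schauder theory shows that $u$ is smooth near the origin.
\end{proof}

\subsection{Partial Regularity}
It remains to count the balls in which the defect is large.

\begin{thm}[Partial Regularity for H\"older Solutions]\label{main1}
Let $0<\beta<2$, let $f$ be smooth and positive, and let $u\in C^\beta$.
\begin{enumerate}
\item If $u$ solves \eqref{complex}, then $u$ is smooth away from a closed set of Hausdorff dimension at most $2n-\beta$. In particular, the bound is $2n-1$ when $u$ is Lipschitz.
\item If $u$ solves \eqref{real}, then $u$ is smooth away from a closed set of Hausdorff dimension at most $n-\beta$.
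\end{enumerate}
\end{thm}
\begin{proof}
It suffices to show that $\dim(\Sigma\cap B')\leq d-\beta$. Fix $0<\gamma<1$ and set $\ell_i:=2^{-i}$. For each large $i$, tile $\R^d$ by cubes of diameter $\ell_i/4$. Call a cube contained in $B'$ \emph{bad} if $\delta_{\ell_i}>\ell_i^\gamma$ at all of its points. By Proposition \ref{defect}, the number $N_i$ of bad cubes satisfies
\[
 N_i\leq C\ell_i^{\beta-\gamma-d}.
\]
Let $Z$ be the set of points which lie in a bad cube for infinitely many $i$. If $s>d-\beta+\gamma$, then $\sum_iN_i\ell_i^s<\infty$, so $\mathcal H^s(Z)=0$. Since $\gamma$ is arbitrary, it is enough to prove that each $x\in B'\setminus Z$ is regular.

For every large $i$, there is a point $x_i\in B'$ with $|x_i-x|\leq\ell_i/4$ and $\delta_{\ell_i}(x_i)\leq\ell_i^\gamma$. Set $A_i:=Hu_{\ell_i}(x_i)\in\Gamma$. By Corollary \ref{osc},
\begin{equation}\label{chain}
 |Hu-A_i\,dy|\big(B_{\ell_i/4}(x)\big)\leq C\ell_i^{d+\gamma/2}\tr A_i .
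\end{equation}
Using \eqref{chain} for $i$ and $i+1$ on the smaller of the two balls, we find
\[
 |A_{i+1}-A_i|\leq C\ell_i^{\gamma/2}(\tr A_i+\tr A_{i+1}).
\]
For large $i$, this implies $\tr A_{i+1}\leq(1+C\ell_i^{\gamma/2})\tr A_i$. The product of these factors converges, so $\tr A_i$ is bounded. Consequently, $A_i$ converges to some $A\in\overline\Gamma$, and $|A_i-A|\leq C_x\ell_i^{\gamma/2}$.

Since $0\leq\delta_{\ell_i}(x_i)\leq\ell_i^\gamma$, we have $P(A)=f(x)>0$, and hence $A\in\Gamma$. Now \eqref{chain} gives
\[
 |Hu-A\,dy|\big(B_r(x)\big)\leq C_xr^{d+\gamma/2}\quad\text{for all small }r.
\]
By Proposition \ref{epsreg}, $x$ is regular.
\end{proof}

\begin{rmk}\label{sharp}
For $m\geq3$ and $\epsilon>0$, Mooney \cite{M1} constructed a convex solution $v$ of $\det D^2v=1$ in a domain of $\R^m$ whose singular set has dimension at least $m-1-\epsilon$. Taking $m=n$, the function $u(z)=4v(\operatorname{Re}z)$ is a locally Lipschitz solution of \eqref{complex} with $f=1$ and $\dim\Sigma\geq2n-1-\epsilon$. Thus $2n-1$ is optimal for $n\geq3$.
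\end{rmk}

Theorem \ref{main1} applies to the Dirichlet problem for \eqref{complex} on a smooth, bounded, strictly pseudoconvex domain with H\"older boundary data and $f$ smooth and positive up to the boundary. Indeed, the solution is then H\"older continuous \cite{BT1}. On the other hand, the following variant of B\l ocki's example \cite{Bl} shows that some continuity assumption is needed.

\begin{rmk}\label{bounded}
Let $\{a_j\}$ be dense in the disc $D:=\{|z|<1/2\}\subset\C$, and let $\epsilon_j>0$ satisfy $\sum\epsilon_j=1/2$. On $D\times D$, set
\[
 \psi(z):=\sum_j\epsilon_j\log|z-a_j|,\qquad
 u(z,\zeta):=|\zeta|^2e^{\psi(z)}+\frac2\pi\int_D\log|z-y|\,e^{-\psi(y)}\,dy .
\]
By Jensen's inequality, $e^{-\psi}\in L^2(D)$. Hence the integral term is bounded and continuous, and $u$ is a bounded plurisubharmonic function. If $\psi$ is replaced by a partial sum, a direct computation gives $\det(u_{a\bar b})=1$ away from finitely many complex lines, which carry no Monge--Amp\`ere mass. These approximations decrease to $u$, so $\det(u_{a\bar b})=1$ in the sense of Bedford and Taylor \cite{BT2}. However, $e^\psi$ is positive almost everywhere and vanishes on a dense set. Thus $u$ is not continuous on any open set.
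\end{rmk}

\section{The Endpoint Estimate for the $k$-Hessian Equation}

All solutions of \eqref{real} are locally Lipschitz, so Theorem \ref{main1} gives $\dim\Sigma\leq n-1$ with no further hypothesis. In the real case, the Pogorelov estimate allows us to reach the endpoint.

Let $u$ be a solution of \eqref{real}, let $B\Subset\Omega$ be a ball, and let $u^j$ be as in Lemma \ref{approx}. Let $v^j\in C^\infty(\overline B)$ be the admissible solution of
\[
 \sigma_k(D^2v^j)=f/2\ \text{ in }B,\qquad v^j=u^j\ \text{ on }\partial B .
\]
By the comparison principle, $v^j\geq u^j$, and $v^j$ converges uniformly on $\overline B$ to a function $v$. Set $w:=v-u$. Then $w\geq0$ in $B$ and $w=0$ on $\partial B$. By Theorem \ref{grad}, $w$ is locally Lipschitz in $B$.

The first proposition is a standard use of Theorem \ref{pog}; compare \cite{CW,M2}.

\begin{prop}\label{contact}
We have $\Sigma\cap B\subset\{w=0\}$.
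\end{prop}
\begin{proof}
Suppose $w(x_0)=4h>0$. Fix $j_0$ with $\|v^{j_0}-v\|_{L^\infty}<h/2$, and set $g:=v^{j_0}-2h$. For large $j$ we have $\|u^j-u\|_{L^\infty}<h/2$, and hence
\[
 w-3h<g-u^j<w-h\quad\text{on }\overline B .
\]
Therefore $D_j:=\{g>u^j\}$ is contained in the fixed compact set $\{w\geq h\}\subset B$. Moreover, $g-u^j\geq h/2$ in a fixed neighborhood of $x_0$. The gradients of $u^j$ are uniformly bounded on $\{w\geq h\}$ by Theorem \ref{grad}. Thus Theorem \ref{pog}, applied in $D_j$, bounds $D^2u^j$ near $x_0$ uniformly in $j$.

The equation is then concave and uniformly elliptic near $x_0$. The Evans--Krylov and Schauder estimates bound all derivatives of $u^j$ there, so $x_0$ is regular.
\end{proof}

Next, we estimate the contact set by means of Moser's logarithmic test function.

\begin{prop}\label{log}
The function $1/w$ is locally integrable in $B$.
\end{prop}
\begin{proof}
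Set $w^j:=v^j-u^j\geq0$ and
\[
 T:=\int_0^1S_k\big(D^2u^j+tD^2w^j\big)\,dt .
\]
By (P3), $T$ is positive definite and divergence free, and
\[
 -\diverge(TDw^j)=\sigma_k(D^2u^j)-\sigma_k(D^2v^j)=f/2 .
\]
Let $\varphi\in C_0^\infty(B)$ and $h>0$. Multiplying by $\varphi^2/(w^j+h)$ and integrating by parts gives
\[
 \frac12\int\frac{f\varphi^2}{w^j+h}
 =\int\frac{2\varphi\,TDw^j\cdot D\varphi}{w^j+h}-\int\frac{\varphi^2\,TDw^j\cdot Dw^j}{(w^j+h)^2}
 \leq\int TD\varphi\cdot D\varphi .
\]
By (P3) and Lemma \ref{CLN}, the right-hand side is bounded independently of $j$ and $h$. Let $j\to\infty$ and then $h\to0$.
\end{proof}

\begin{thm}[Partial Regularity for the $k$-Hessian Equation]\label{main2}
Let $2\leq k\leq n$, let $f$ be smooth and positive, and let $u$ be any solution of \eqref{real}. Then $u$ is smooth away from a closed set $\Sigma$ with
\[
 \mathcal H^{n-1}(\Sigma)=0 .
\]
Moreover, $\dist(\cdot,\Sigma)^{-1}$ is locally integrable in $\Omega$.
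\end{thm}
\begin{proof}
Let $x_0\in\Sigma$ and take $B=B_{4r}(x_0)\Subset\Omega$. If $x\in B_r(x_0)$, then any point of $\Sigma$ nearest to $x$ lies in $B_{2r}(x_0)$. By Proposition \ref{contact} and the Lipschitz bound for $w$,
\[
 w(x)\leq C\dist(x,\Sigma).
\]
Proposition \ref{log} now shows that $\dist(\cdot,\Sigma)^{-1}$ is integrable on $B_r(x_0)$. In particular, $\Sigma$ has Lebesgue measure zero there.

Let $\Sigma_s:=\{x\in B_r(x_0):\dist(x,\Sigma)<s\}$. By dominated convergence,
\[
 \frac{|\Sigma_s|}{s}\leq\int_{\Sigma_s}\frac{dx}{\dist(x,\Sigma)}\to0\quad\text{as }s\to0 .
\]
A maximal disjoint family of balls of radius $s$ centered on $\Sigma\cap B_{r/2}(x_0)$ therefore has $o(s^{1-n})$ members. The balls with the same centers and radius $2s$ cover this set, so it has $\mathcal H^{n-1}$-measure zero.
\end{proof}

\begin{rmk}
Let $3\leq k\leq n$ and let $v$ be as in Remark \ref{sharp} with $m=k$. Then $u(x)=v(x_1,\ldots,x_k)$ solves \eqref{real} with $f=1$, and $\dim\Sigma\geq n-1-\epsilon$. Hence the $n-1$ in Theorem \ref{main2} is optimal for all such $k$ and $n$.
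\end{rmk}

The next two consequences were obtained in \cite{M1} for $k=n$, and we derive them in the same way.

\begin{coro}[Sobolev Regularity]
Every solution of \eqref{real} belongs to $W^{2,1}_{\mathrm{loc}}(\Omega)$.
\end{coro}
\begin{proof}
Since $u$ is subharmonic and locally Lipschitz, the measure $\Delta u$ locally satisfies $\Delta u(B_r(x))\leq Cr^{n-1}$. Thus $\Delta u(\Sigma)=0$ by Theorem \ref{main2}. By (P4) and Lemma \ref{approx}, $|D^2u|\leq\Delta u$ as measures. As $u$ is smooth away from $\Sigma$, the measure $D^2u$ has no singular part.
\end{proof}

\begin{coro}[Unique Continuation]
If $\Omega$ is connected and two solutions of \eqref{real} agree on a non-empty open set, then they agree in $\Omega$.
\end{coro}
\begin{proof}
The union of the two singular sets is closed and $\mathcal H^{n-1}$-null, so its complement is connected and dense. There, the difference of the solutions satisfies a linear elliptic equation with smooth coefficients. It vanishes by Aronszajn's theorem \cite{Ar}.
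\end{proof}

Proposition \ref{log} has a complex analogue with the same proof, but our proof of Proposition \ref{contact} depends on Theorem \ref{pog}, which we have only in the real case. We therefore do not obtain the endpoint for \eqref{complex}. Our results also leave a gap between H\"older solutions and the bounded solution in Remark \ref{bounded}.

\begin{ques}
Is $\mathcal H^{2n-1}(\Sigma)=0$ for Lipschitz solutions of \eqref{complex}? Is every continuous solution of \eqref{complex} smooth outside a closed set of measure zero?
\end{ques}

\end{document}
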